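\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\ic}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tpw}{T^{\mathrm{pw}}}
\newcommand{\Tre}{T^{\mathrm{re}}}
\newcommand{\Pbad}{\Pi_{\mathrm{bad}}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
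\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Full dimensional invariant tori for NLS on $\T^d$]{A set of positive measure of Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonlinear Schr\"odinger equations without external parameters on the square torus $\T^d$, $d\geq 2$, including the cubic one. We prove that every neighborhood of the origin contains full dimensional invariant tori, and that these tori fill a set of positive measure for Gaussian measures of any Gevrey class. Thus, with positive probability, a random smooth solution is global and almost periodic, and it transfers no energy to high frequencies. The resonances carried by the rectangles of $\Z^d$ cannot be broken by the amplitudes of their own vertices. The main new point is that, near a plane wave, they are broken by the much larger amplitudes of well chosen lower modes.
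\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the small and smooth solutions of the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}\tag{NLS}
\ic\partial_t u+\Delta u=f(|u|^2)u,\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad d\geq2,
\end{equation}
where $f$ is real analytic near the origin, $f(0)=0$ and $f'(0)\neq0$. The flow of the linear equation preserves the moduli of the Fourier coefficients $u_j$, hence the straight tori
$$
\mathbf T_\xi:=\{u\ |\ \forall j\in\Z^d,\ |u_j|^2=\xi_j\}.
$$
For a nearly integrable system with finitely many degrees of freedom, the KAM theorem provides Lagrangian invariant tori filling a set of positive measure. A basic goal of KAM theory for PDEs is to decide whether this remains true for an equation such as \eqref{eq:NLS}. Finite dimensional tori cannot settle the matter, nor can tori whose amplitudes decay extremely fast, because the usual random initial data almost surely miss them.

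\medskip

On the circle, finite dimensional tori were constructed by Kuksin--P\"oschel \cite{KP96}. When a random convolution potential is added to the equation, Bourgain \cite{Bou05} obtained maximal tori, on which $|u_j|\sim e^{-c\sqrt{|j|}}$ for all $j$ (see also \cite{BMP21,Con24}), and Biasco--Corsi--Gentile--Procesi \cite{BCGP24} proved that such tori carry most small Gevrey data. External parameters were removed only recently, by developing P\"oschel's method \cite{Pos02}. Bernier--Gr\'ebert--Robert \cite{BGR24} constructed infinite dimensional tori based on lacunary sets of modes (see \cite{WY26} for a related result on perturbed mKdV equations). Then Bernier--Procesi \cite{BP26} constructed full dimensional ones. In \cite{BGR24,BP26} the space dimension is one and the amplitudes decay superexponentially.

\medskip

Much less is known for $d\geq 2$. Quasi-periodic solutions were constructed in \cite{Bou98,EK10,PX13} with a convolution potential, and in \cite{GXY11,PP15,Wan16} without it. Full dimensional tori are considered in \cite{CWW21}, again with a convolution potential. For \eqref{eq:NLS} itself, stability is known for long but finite times, near plane waves \cite{FGL13} and near small finite gap solutions \cite{MP18}; see \cite{BC24} for non rectangular tori. In the opposite direction, on $\T^2$ small solutions of the cubic equation can undergo an arbitrarily large growth of their Sobolev norms \cite{CKSTT10}, and unbounded orbits are constructed in the recent preprint \cite{Che26}.

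The difference with the circle comes from the quartic resonances
$$
j_1-j_2+j_3-j_4=0,\qquad |j_1|^2-|j_2|^2+|j_3|^2-|j_4|^2=0.
$$
They are trivial if $d=1$, but for $d\geq2$ every rectangle of $\Z^d$ gives one. If the four amplitudes are comparable, the coupling between the vertices is as strong as the frequency shift which they produce. So the first Birkhoff normal form at the origin is not close to an integrable one. Moreover, the smoothing effect on which \cite{BGR24,BP26} rely is not available.

\medskip

In this paper we prove that, in spite of these resonances,
\begin{center}
\emph{in any dimension $d\geq2$, the full dimensional invariant tori of \eqref{eq:NLS}\\ fill a set of positive Gaussian measure.}
\end{center}
Their amplitudes decay like $e^{-|j|^\alpha}$, for any prescribed $\alpha\in(0,1)$. As far as we know, even the existence of one full dimensional torus for \eqref{eq:NLS} was open for $d\geq2$.

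\subsection*{Notations}
We set $\langle x\rangle=(1+|x|^2)^{1/2}$, $\cZ=\Z^d\setminus\{0\}$ and $g=f'(0)$. Integrals over $\T^d$ are normalized. The letter $k$ stands for a finitely supported element of $\Z^{\cZ}$, $|k|=\sum|k_j|$, and $(e_j)$ is the canonical basis. For a weight $\sm$ we write $\|z\|_{\sm,p}=\|(\sm(j)z_j)_j\|_{\ell^p}$.

\section{Main results}

\subsection{More context}
We fix $s\geq d$ and work in $H^s=H^s(\T^d;\mathbb C)$, with its usual symplectic form. We use the notion of full dimensional torus introduced in \cite{BP26}.

\begin{definition}
A homeomorphism $\Psi:X\to Y$ between subsets of $H^s$ is a \emph{symplectic deformation} if there are bounded, invertible, symplectic operators $D\Psi(x)$, depending continuously on $x\in X$ in operator norm, such that
$$
\|\Psi(x')-\Psi(x)-D\Psi(x)(x'-x)\|_{H^s}=o(\|x'-x\|_{H^s})\quad\text{as }x'\to x\text{ in }X.
$$
A \emph{full dimensional torus} is the image by a symplectic deformation of a straight torus $\mathbf T_\xi\subset H^s$ with $\xi_j>0$ for all $j\in\Z^d$.
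\end{definition}

The tangent cones of such a torus are Lagrangian subspaces \cite[Section 4]{BP26}.

We fix $\alpha\in(0,1)$ and denote by $\mu$ the law of the random function
$$
u=\sum_{j\in\Z^d}X_j\,e^{-|j|^\alpha}e^{\ic j\cdot x}.
$$
The main example is that of independent standard complex Gaussian variables $X_j$. More generally, we only assume that the $X_j$ are independent and rotation invariant and that, for some $C>0$, $\mathbb E|X_j|\leq C$ and $X_j$ has a density which is at most $C\langle j\rangle^C$ on $\mathbb C$ and at least $C^{-1}\langle j\rangle^{-C}$ on the unit disc.

\subsection{The result}

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $f$ be analytic with $f(0)=0$, $f'(0)\neq0$. For every $\eta>0$ there is a compact subset $\mathcal K$ of $\{\|u\|_{H^s}<\eta\}$, with
$$\mu(\mathcal K)>0,$$
such that every $u^0\in\mathcal K$ belongs to a full dimensional torus $\mathcal T=\Psi(\mathbf T_\xi)$ with the following properties.
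\begin{itemize}
\item[(i)] There is $\varpi\in\R^{\Z^d}$ such that, for all $v\in\mathbf T_\xi$, the function $t\mapsto\Psi\big(\sum_j v_je^{-\ic\varpi_jt}e^{\ic j\cdot x}\big)$ is a global solution of \eqref{eq:NLS}.
\item[(ii)] We have $|\varpi_j-|j|^2|\leq\eta$, and the numbers $\varpi_j-\varpi_0$, $j\neq0$, are rationally independent.
\item[(iii)] If $\sm(j)=\langle j\rangle^\sigma e^{\theta|j|^\alpha}$ with $0\leq\sigma\leq s$, $0\leq\theta\leq1$, and if $1\leq p\leq\infty$, then
$$
\forall u\in\mathcal T,\qquad\big\|(|u_j|-|u^0_j|)_j\big\|_{\sm,p}\leq\eta\|u^0\|_{\sm,p}.
$$
\end{itemize}
\end{theorem}

\begin{corollary}
With positive probability, the solution of \eqref{eq:NLS} with initial law $\mu$ is global, almost periodic in $H^s$, and satisfies $\sup_{t\in\R}\|u(t)\|_{H^s}\leq(1+\eta)\|u(0)\|_{H^s}$.
\end{corollary}

We may also choose $|X_j|\leq1$ with $\sum_j\mathbb P(|X_j|<3/4)<\infty$. Then (iii) and the Borel--Cantelli lemma give Bourgain's maximality estimate, up to finitely many modes.

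\begin{corollary}
There are arbitrarily small full dimensional invariant tori $\mathcal T$ for \eqref{eq:NLS} such that, for all but finitely many $j\in\Z^d$,
$$
\forall u\in\mathcal T,\qquad \tfrac12e^{-|j|^\alpha}\leq|u_j|\leq2e^{-|j|^\alpha}.
$$
\end{corollary}

\subsection{Comments about the result}
\begin{itemize}
\item The equation and the measure are both fixed. The theorem covers the focusing and defocusing cubic equations in every dimension, including the energy supercritical ones.
\item Compared with \cite{BP26}, we pass from the circle to $\T^d$, from superexponential to Gevrey decay, and from existence to positive measure in the phase space. No result of \cite{BP26} is used in the proof.
\item We do not prove that \emph{most} small data lie on invariant tori. The set $\mathcal K$ is close to a small plane wave and its measure is very small. In fact one should not expect (iii) for most small data, since on the first nonlinear time scale they follow the resonant system of \cite{CKSTT10}, which does not preserve the actions. Our proof does show that the conditional probability of $\mathcal K$ in a suitable small box is close to one.
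\item The proof does not cover polynomially decaying amplitudes, for the reason given in Section \ref{sub:disc}.
\end{itemize}

\section{Formalism and discussions about the proof}

\subsection{Hamiltonian formalism}
The Hamiltonian of \eqref{eq:NLS} is $H=\int|\nabla u|^2+\mathsf F(|u|^2)$, where $\mathsf F'=f$ and $\mathsf F(0)=0$. As in \cite{FGL13}, we use the chart
$$
u=\mathcal C(\rho,\varphi,v):=e^{\ic\varphi}\Big(\sqrt{\rho-\|v\|_{L^2}^2}+v\Big),\qquad v=\sum_{j\in\cZ}v_je^{\ic j\cdot x}.
$$
It is symplectic, since $\operatorname{Im}\int\bar u\,\mathrm du=\rho\,\mathrm d\varphi+\operatorname{Im}\sum\bar v_j\mathrm dv_j$. None of our Hamiltonians depends on $\varphi$. The equations of a Hamiltonian $\chi(\rho,z)$ are
$$
\dot\rho=0,\qquad \dot\varphi=-\partial_\rho\chi,\qquad \dot z=X_\chi(z):=-\ic\partial_{\bar z}\chi .
$$
Thus our changes of variables preserve $\rho$ and shift $\varphi$ by a function of $(\rho,z)$, and we often omit $\rho$ and $\varphi$. We set
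$$
\{P,\chi\}=\ic\sum_{j\in\cZ}\big(\partial_{\bar z_j}P\,\partial_{z_j}\chi-\partial_{z_j}P\,\partial_{\bar z_j}\chi\big),\qquad I_j=|z_j|^2,\qquad Z_2=\sum_{j\in\cZ}|j|^2I_j .
$$
On complex domains $z_j^+=z_j$ and $z_j^-=\bar z_j$ are independent variables. The \emph{exponent} of a monomial $\mathsf M$ is the vector $k$ such that $k_j$ is the power of $z_j$ minus that of $\bar z_j$. The monomial is \emph{integrable} if $k=0$, its \emph{momentum} is $\sum k_jj$, and we set $\sfp=\sum k_j|j|^2$. We have $\{\sum\omega_jI_j,\mathsf M\}=\ic(k\cdot\omega)\mathsf M$.

\subsection{Global constants}
We set $\beta=\sqrt\alpha$ and $\nu=100(2d+5)$. The following objects are chosen in this order.
\begin{itemize}
\item An integer $b\geq1000$ depending only on $d$ and $\alpha$ (Section \ref{sec:meas}). For $n\geq1$ we set $\delta_n=(6000\,b\,n^2)^{-1}$ and $K_n=600\,b^n/\delta_n+3$.
\item A finite set $\cS_0\subset\cZ$ (Lemma \ref{lem:S0}), and $\zeta^*\in(1,2)^{\cS_0}$ with rationally independent entries. Constants denoted by $C_*$ depend only on $d,\alpha,f$ and on the objects chosen so far.
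\item A large number $N_1$.
\item A small mass $\rho_*>0$ such that $\rho_*f'(\rho_*)$ is transcendental. This excludes only countably many values.
\item A vector $\zeta$ close to $\zeta^*$ (Lemma \ref{lem:zeta}).
\item A number $\varepsilon>0$, small with respect to everything else.
\end{itemize}
For $n\geq0$ we set $r_n=e^{-L_n}=\varepsilon^{100b^n}$ and $\gamma_n=r_n^{1/100}$. We introduce the weight
$$
w(x)=\Lambda x^{\alpha/2}+\beta x^\alpha,\qquad w(j):=w(|j|),
$$
where the large number $\Lambda$ and the numbers $N_n$, $n\geq 2$, are determined by $(1-\beta)w(N_n)=3L_{n+1}$ for all $n\geq1$. We have
\begin{equation}\label{eq:w}
(x/y)^{\alpha}\leq w(x)/w(y)\leq(x/y)^{\alpha/2}\qquad(0<x\leq y).
\end{equation}
Hence $N_{n+1}\geq bN_n$ and, $N_1$ being large, $e^{w(a)}\leq\varepsilon^{-1/4}$ for $a\in\cS_0$. We set
$$
\cS_n=\{j\in\cZ\ |\ |j|\leq N_n\}\quad(n\geq1),\qquad
W_j=\begin{cases}L_0/300&\text{if }j\in\cS_0,\\ L_n&\text{if }j\in\cS_n\setminus\cS_{n-1}.\end{cases}
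$$
The quantities $N_{n+1}$, $K_{n+1}$, $\delta_{n+1}^{-1}$ are bounded by a power of $L_n$. Any fixed power of them is therefore at most $r_n^{-1/1000}$, and we use this without comment. The exponents to be treated at step $n\geq1$ are those of
$$
\cN_n=\Big\{k\ \Big|\ k|_{\cS_n}\neq0,\quad\sum_{j\in\cS_n}|k_j|W_j\leq\frac{2L_n}{\delta_n},\quad\sum_{j\notin\cS_n}|k_j|\leq3\Big\}.
$$
They satisfy $|k|\leq K_n$.

Let $E$ be the space with norm $\|z\|_E=\sum_j e^{w(j)}|z_j|$. Let $z^*_a=\varepsilon\sqrt{\zeta_a}$ on $\cS_0$ and $z^*_j=0$ elsewhere. A real point $(\rho,z)$ is \emph{admissible} if $|\rho-\rho_*|\leq r_1^3$ and $\sum_je^{w(j)}\big||z_j|-z_j^*\big|\leq r_1^{3/2}$. In that case, for all $j\in\cZ$ and $n\geq0$,
\begin{equation}\label{eq:adm}
\|z\|_{H^s}\leq\|z\|_E\leq\varepsilon^{1/2},\qquad|z_j|e^{\beta w(j)}\leq e^{-1.2W_j},\qquad\sum_{i\notin\cS_n}|z_i|e^{\beta w(i)}\leq r_{n+1}^{3/2}.
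\end{equation}

\subsection{Discussions about the proof}\label{sub:disc}

\subsubsection{General strategy}
We follow each initial datum through a sequence of normal forms, as in Arnold's proof of the KAM theorem \cite{Arn63}. At step $n$ the modes of $\cS_n$ are tangential. As in \cite{BGR24,BP26}, we remove the non integrable terms of degree at most three in the other modes. This keeps the twist matrix $T(\ell,j)=\partial_{I_\ell}\omega_j$ almost constant along the iteration.

\subsubsection{Small divisors and twist condition}
To make $k\cdot\omega$ non resonant, we look for a mode $\ell$ such that $(Tk)(\ell):=\sum_jT(\ell,j)k_j$ is not too small. The usual choice is a mode in the support of $k$, and it is too weak for a rectangle. Near a plane wave of mass $\rho$, however, three wave interactions add to $T(\ell,j)$ the term $\rho g^2G(\ell,j)$, where
\begin{equation}\label{eq:G}
G(\ell,j)=\frac2{\ell\cdot(j-\ell)}+\frac2{j\cdot(\ell-j)}-\frac2{\ell\cdot j}.
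\end{equation}
The first fraction is singular on the sphere of diameter $[0,j]$. This sphere passes through the origin, so there are lattice points $\ell$ very close to it with $|\ell|\leq 2|j|^{0.95}$. The action $I_\ell$ then moves $\omega_j$ relatively to the frequencies of all the other modes involved in $k$, even the nearest ones. With Gevrey decay, the typical size of $I_\ell$ is larger than any fixed positive power of that of $I_j$. So $I_\ell$ is as efficient as an external parameter. This is what fails with polynomial decay.

When $|k|$ is large with respect to the radius of its support, we use the hyperplane $j\cdot(\ell-j)=0$ instead of the sphere. The lowest modes, below which there is no room, are treated by means of finitely many modes $\cS_0$ in general position.

\subsubsection{T\"oplitz coefficients}
These singularities are weak, and we must show that the corrections to $T$ cannot cancel them. We also have to impose Melnikov conditions on infinitely many normal modes at once. Both points follow from one property: a coefficient of the Hamiltonian hardly changes when its indices vary in such a way that each simple quadratic polynomial in them either keeps its value or stays large. This is a variant of the T\"oplitz--Lipschitz and quasi-T\"oplitz properties of \cite{EK10,PX13}. Like the action-T\"oplitz property of \cite{BP26}, it concerns terms of all degrees, so that it controls $T$ and not only $\omega$.

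\section{Analytic Hamiltonians with T\"oplitz coefficients}

In this section, the constants $C$ depend only on $d$.

\subsection{An algebra of coefficients}
Let $\cQ_q$ be the set of the polynomials on $(\Z^d)^q$ of the form
$$
p(\bj)=\sum_{a\leq a'}c_{aa'}\,j_a\cdot j_{a'}+\sum_am_a\cdot j_a+c,\qquad c_{aa'},c\in\Z,\quad m_a\in\Z^d.
$$
The \emph{height} $|p|$ is one plus the sum of the moduli of the coefficients of $p$, seen as a polynomial in $dq$ variables. For integers $x,y$ we set $\mathsf d(x,y)=\one_{x\neq y}(\langle x\rangle^{-1}+\langle y\rangle^{-1})$.

\begin{definition}
For $F:(\Z^d)^q\to\mathbb C$, we set $\|F\|_\cA=\sup|F|+\inf\sum_pc_p|p|^\nu$, the infimum being over the families $c_p\geq0$ such that
\begin{equation}\label{eq:A}
\forall\bj,\bj',\qquad|F(\bj)-F(\bj')|\leq\sum_{p\in\cQ_q}c_p\,\mathsf d(p(\bj),p(\bj')).
\end{equation}
The same expression with $\nu$ replaced by $0$ is denoted by $\|F\|_{\cA^0}$.
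\end{definition}

These are Banach algebra norms. Functions defined on a subset are extended by zero.

\begin{lemma}\label{lem:A}
\begin{itemize}
\item[(i)] If $(\mathsf L\bj)_{a'}=\sum_ac_{a'a}j_a+m_{a'}$, with integer coefficients such that $\sum_a|c_{a'a}|+|m_{a'}|\leq h$, and $h\geq1$, then $\|F\circ\mathsf L\|_\cA\leq h^{2\nu}\|F\|_\cA$ and $\|F\circ\mathsf L\|_{\cA^0}\leq\|F\|_{\cA^0}$.
\item[(ii)] For $p\in\cQ_q$ we have $\|\one_{p=0}\|_\cA\leq1+|p|^\nu$.
\item[(iii)] Let $p\in\cQ_q$ and $0<\gamma\leq1$. If $F$ vanishes wherever $|p+\psi|<\gamma$, then
$$
\Big\|\frac F{p+\psi}\Big\|_\cA+\Big\|\frac{(p+\ic)F}{p+\psi}\Big\|_\cA\leq C\gamma^{-2}(1+\|\psi\|_\cA)^2|p|^\nu\|F\|_\cA.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Point (i) follows from $|p\circ\mathsf L|\leq h^2|p|$, and (ii) is clear. For (iii), compare the values of $1/(p+\psi)$ at two points where $|p+\psi|\geq\gamma$. If $p(\bj)=p(\bj')$, they differ by at most $\gamma^{-2}|\psi(\bj)-\psi(\bj')|$. Otherwise we use $|p+\psi|^{-1}\leq C\gamma^{-1}(1+|\psi|)\langle p\rangle^{-1}$ at both points. If $|p+\psi|<\gamma$ at $\bj'$, we use $F(\bj)=F(\bj)-F(\bj')$. This bounds the first term. The second function equals $F+(\ic-\psi)F/(p+\psi)$.
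\end{proof}

Let $\fh$ be either $\Z^d$ or a lattice hyperplane. A sequence in $\fh$ is \emph{generic} if $|p|\to\infty$ along it for every $p\in\cQ_1$ which is not constant on $\fh$. We mainly use the hyperplanes
$$
\fh_J=\{\ell\in\Z^d\ |\ J\cdot(\ell-J)=0\},\qquad J\in\cZ.
$$

\begin{lemma}[Limits at infinity]\label{lem:lim}
Let $F:\Z^d\to\mathbb C$ satisfy \eqref{eq:A} with $\sum c_p<\infty$. Then $F$ has a common limit $F(\fh)$ along the generic sequences of $\fh$, denoted by $F(\infty)$ if $\fh=\Z^d$. Moreover:
\begin{itemize}
\item[(i)] For $\ell\in\fh$ we have $|F(\ell)-F(\fh)|\leq\sum c_p\langle p(\ell)\rangle^{-1}$, the sum being over the $p$ which are not constant on $\fh$.
\item[(ii)] Let $J\in\cZ$, $\fh\in\{\fh_J,\Z^d\}$ and let $Y\geq2$ be an integer. There is a random point $\ell\in\fh$, with $|\ell|\leq d|J|Y$, such that $\mathbb E|F(\ell)-F(\fh)|\leq C\|F\|_{\cA^0}Y^{-1}\log Y$.
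\item[(iii)] If $y\in\cZ$ and $\fh^t=\{\ell\cdot y=t|y|^2\}$, then $\sum_{t\in\Z}|F(\fh^t)-F(\infty)|^2\leq C\|F\|_{\cA^0}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
There are $d-1$ independent integer vectors $b_i\perp J$ of length at most $|J|$. Take $\ell=J+\sum n_ib_i$, with the $n_i$ independent and uniform in $\{1,\dots,Y\}$, and proceed likewise for the other sets $\fh$. A non constant polynomial of degree at most two takes any given value with probability at most $2/Y$. So $\mathbb E\langle p(\ell)\rangle^{-1}\leq CY^{-1}\log Y$ if $p$ is not constant on $\fh$. In particular generic sequences exist. The existence of the limit and (i) follow from \eqref{eq:A} by dominated convergence, and (ii) follows from (i). Finally, a non constant $p\in\cQ_1$ which is constant on one $\fh^t$ is constant on all of them, with value $a_pt+a_p'$ where $a_p\in\Z\setminus\{0\}$. By (i), $|F(\fh^t)-F(\infty)|\leq\sum c_p\langle a_pt+a_p'\rangle^{-1}$, the sum being over these $p$. This gives (iii).
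\end{proof}

\begin{lemma}[Covering]\label{lem:cover}
There is $c_0=c_0(d)>0$ with the following property. For $q\leq3$ and $0<\gamma<1$, there are a finite partition $(U_i)$ of $(\Z^d)^q$ and numbers $\epsilon_i\geq\gamma$ such that $\sum\epsilon_i\leq C\gamma^{c_0}$ and the oscillation of any $F$ on $U_i$ is at most $\epsilon_i\|F\|_\cA$.
\end{lemma}

\begin{proof}
The group $\cQ_q$ has rank at most $D=3d+7$. Define $M_0<\dots<M_{D+1}=1/\gamma$ by $M_{n+1}=M_n^{D(D+1)+1}$. Given $\bj$, let $V_n$ be the real span of the $p$ with $|p|\leq M_n$ and $|p(\bj)|\leq M_n$. These spaces increase, so $V_n=V_{n+1}$ for some $n\leq D$. We label $\bj$ by such an $n$, by a basis of $V_n$ made of such polynomials, and by their values at $\bj$. There are at most $CM_n^{D(D+1)}$ labels with a given $n$. If $\bj$ and $\bj'$ have the same label, every $p\in V_n$ takes the same value at both points. Any other $p$ has height larger than $M_{n+1}$, or has modulus larger than $M_{n+1}$ at both points. So we can take $\epsilon_i=2/M_{n+1}$, and $\sum\epsilon_i\leq C/M_0$.
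\end{proof}

\subsection{The class of Hamiltonians}
A \emph{frame} $(\cS,W,L,\cO)$ consists of a finite set $\cS\subset\cZ$, of numbers $L\geq1$ and $W_j\in[1,L]$, $j\in\cS$, and of a set $\cO$ of real points $I=(\rho,(I_j)_{j\in\cS})$ with $0\leq I_j\leq\frac12e^{-2.02W_j}$. We put $N=1+\max_{\cS}|j|$, with $N=1$ if $\cS=\emptyset$. For $\tau\in[1,1.01]$, $\cO(\tau)$ is the union of the complex polydiscs centered on $\cO$ with radii $\frac12e^{-\tau L}$ in $\rho$ and $\frac12e^{-\tau(W_j+L)}$ in $I_j$.

For $\bm\in\Z^\cS$ we set $z^{\bm}=\prod_j(z_j^{\operatorname{sign}m_j})^{|m_j|}$ and $|\bm|_W=\sum|m_j|W_j$. A \emph{Hamiltonian in this frame} is a series
$$
P=\sum_{\bm\in\Z^\cS}\ \sum_{q\geq0}\ \sum_{\sigma\in\{\pm\}^q}\ \sum_{\bj\in(\cZ\setminus\cS)^q}P_{\bm,\sigma}(I;\bj)\,z^{\bm}z_{j_1}^{\sigma_1}\cdots z_{j_q}^{\sigma_q}
$$
which is real at real points, contains only monomials of zero momentum, and whose coefficients are symmetric in the pairs $(j_a,\sigma_a)$. We call $q$ the \emph{degree}.

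Given a coefficient $F=P_{\bm,\sigma}(I;\cdot)$, give the same index $\ell$ to two slots of opposite signs and freeze the other indices. This defines a function $\tilde F(\ell)$. We set
$$
[F]=\sup\sum_{J\in\cZ}|\tilde F(\fh_J)-\tilde F(\infty)|,\qquad\tn F=\|F\|_\cA+[F],
$$
the supremum being over the two slots and the frozen indices. We require the coefficients to be holomorphic in $I\in\cO(\tau)$ for this norm, and we define
$$
\|P\|_\tau=\sum_{\bm,q}e^{-\tau(|\bm|_W+qL)}\sup_{I\in\cO(\tau)}\ \max_{\sigma\in\{\pm\}^q}\tn{P_{\bm,\sigma}(I;\cdot)},\qquad\|\chi\|^*_\tau=\|\chi\|_\tau+\|\{Z_2,\chi\}\|_\tau.
$$
The series converges, and $|P|\leq\|P\|_\tau$, when $I\in\cO(\tau)$, $|z_j^\pm|\leq e^{-\tau W_j}$ on $\cS$ and $\sum_{j\notin\cS,\pm}|z_j^\pm|\leq e^{-\tau L}$.

Inserting a factor $z_\ell\bar z_\ell$ does not change the exponent of a monomial. Hence multiplication of the coefficients by a bounded function of the exponent is bounded for $[\,\cdot\,]$. By Lemma \ref{lem:A}(ii), the projections in
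$$
P=\Pi_{\mathrm{nor}}P+\Pbad P+\Pi_{\geq4}P
$$
are therefore bounded by $C$. Here $\Pi_{\geq4}$ keeps the terms of degree at least $4$, $\Pbad$ keeps the non integrable terms of degree at most $3$, and $\Pi_{\mathrm{nor}}$ keeps the integrable terms of degree $0$ and $2$.

We write the integrable part of degree at most $4$ of $P$ as
$$
h(I)+\sum_{j\notin\cS}\lambda_j(I)I_j+\frac12\sum_{\ell,j\notin\cS}T(I;\ell,j)I_\ell I_j,
$$
with $T$ symmetric. For $\ell\in\cS$ and $j\in\cZ$ we set $\lambda_\ell=\partial_{I_\ell}h$ and $T(\ell,j)=T(j,\ell)=\partial_{I_\ell}\lambda_j$. The \emph{frequencies} of $Z_2+P$ are $\omega_j=|j|^2+\lambda_j$ and its \emph{twist matrix} is $T$. We set
$$
\tn T=\|T\|_\cA+\sup_j\sum_{J\in\cZ}|T(\fh_J,j)-T(\infty,j)|.
$$
A derivative in $I$, or the removal of a normal factor $I_j$, costs at most $Ce^{2.02L}$. So on $\cO(1.01)$,
\begin{equation}\label{eq:cauchy}
\begin{aligned}
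|\partial_\rho h|+\|\lambda\|_\cA&\leq(2N)^Ce^{2.02L}\|P\|_{1.005},\\
\|\partial_\rho\lambda\|_\cA+\tn T&\leq(2N)^Ce^{4.04L}\|P\|_{1.005}.
\end{aligned}
\end{equation}

\begin{lemma}[Opening new sites]\label{lem:open}
Let $(\cS',W,L',\cO')$ be a second frame, with $\cS\subset\cS'$ and the same $W_j$ on $\cS$. Assume that $L\leq W_*\leq L'$, that $W_j\geq W_*$ on $\cS'\setminus\cS$, and that $\cO'(\tau)$ projects into $\cO(\tau)$. If $P$ is homogeneous of degree $q$ in the first frame, then it is a Hamiltonian in the second one, of norm at most $\big((2N')^Ce^{L-W_*}\big)^q\|P\|_\tau$.
\end{lemma}

\begin{proof}
Each of the $q$ slots either remains normal or is frozen at one of the new signed sites. This gives at most $(1+2\#\cS')^q$ choices. By Lemma \ref{lem:A}, freezing these slots and restricting the others to $\cZ\setminus\cS'$ costs at most $(2N')^{Cq}$, and it does not increase $[\,\cdot\,]$. We then replace each $z_j\bar z_j$, $j\in\cS'$, by $I_j$, which is bounded by $e^{-2\tau W_j}$ on $\cO'(\tau)$. Each slot now carries a weight at most $e^{-\tau W_*}$ instead of $e^{-\tau L}$.
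\end{proof}

\subsection{Cohomological equations, Poisson brackets and flows}
A Hamiltonian has \emph{order} $K$ if all its terms satisfy $|\bm|+q\leq K$. Let $B$ have order $K$, and let $\omega_j=|j|^2+\lambda_j(I)$ with $\|\lambda\|_\cA\leq2$. Assume that $|k\cdot\omega|\geq\gamma$ on $\cO(\tau)$ for all the exponents $k$ occurring in $B$. Multiplying each term of $B$ by $\ic/(k\cdot\omega)$, we get a Hamiltonian $\chi$, which we call the \emph{generator associated with $B$}. By Lemma \ref{lem:A}(iii),
\begin{equation}\label{eq:coho}
\|\chi\|_\tau^*\leq(2KN)^C\gamma^{-2}\|B\|_\tau .
\end{equation}
Holomorphy in $I$ follows from the same lemma and a Neumann series. The next proposition is proved in Appendix \ref{app:poisson}.

\begin{proposition}\label{prop:poisson}
Let $\chi$ have order $K$ and let $1\leq\tau<\tau+\delta\leq\tau'<\tau'+\delta'\leq1.01$. Then
$$
\|\{P,\chi\}\|_{\tau'+\delta'}\leq\frac{(2KN)^Ce^{2.02L}}{\delta\delta'}\|P\|_{\tau'}\|\chi\|_\tau^*.
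$$
\end{proposition}

Applying it $n$ times with $\delta'=\delta/n$, and writing $\mathrm{ad}_\chi P=\{P,\chi\}$, we get
\begin{equation}\label{eq:lie}
\tfrac1{n!}\|\mathrm{ad}_\chi^nP\|_{\tau+2\delta}\leq\big((2KN)^Ce^{2.02L}\delta^{-2}\|\chi\|_\tau^*\big)^n\|P\|_\tau.
\end{equation}

An even weight $\sm$ on $\cZ$ is \emph{tame} if $\sm(j)\leq\sm(j_1)\prod_{a\geq2}e^{\beta w(j_a)}$ whenever $j=\pm j_1\pm\dots\pm j_q$ and $|j_1|=\max|j_a|$. As in \cite{Bou05}, we use the strict subadditivity of $x^\alpha$, in the form $(x_1+\dots+x_q)^\alpha\leq x_1^\alpha+\alpha\sum_{a\geq2}x_a^\alpha$ for $x_1=\max x_a$. It shows that $e^w$ and the weights of Theorem \ref{thm:main} are tame.

\begin{lemma}[Vector fields]\label{lem:vf}
Let $\chi$ have order $K$ and let $\sm$ be tame. At any complex point such that
\begin{equation}\label{eq:dom}
I\in\cO(1.01),\qquad|z_j^\pm|e^{\beta w(j)}\leq e^{-1.01W_j}\ \ (j\in\cS),\qquad\sum_{j\notin\cS,\pm}|z_j^\pm|e^{\beta w(j)}\leq e^{-1.01L},
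\end{equation}
we have $|\partial_\rho\chi|\leq Ce^{1.01L}\|\chi\|_{1.005}$ and
$$
\|X_\chi(z)\|_{\sm,p}\leq CK^2e^{2.02L}\|\chi\|_{1.005}\|z\|_{\sm,p}.
$$
For the $H^s$ norm, the factors $e^{\beta w(j)}$ can be removed from \eqref{eq:dom} if $K^2$ is replaced by $K^{s+2}$.
\end{lemma}

\begin{proof}
Cauchy's estimate bounds $\partial_\rho\chi$, and also the terms $z_j^\mp\partial_{I_j}\chi$ in which the derivative falls on a coefficient. In the other terms, single out the differentiated factor and a remaining factor of largest index. This can be done in at most $K^2$ ways. Since the momentum is zero, the weight $\sm$ can be moved to the second factor, at the price of $e^{\beta w}$ on each of the others, or of $K^s$ in the case of $H^s$. We conclude by Young's inequality. The two factors singled out account for $e^{2.02L}$.
\end{proof}

We deduce bounds on flows by Gr\"onwall's lemma, applied if necessary to the tame weights $\min(\sm,R)$ with $R\to\infty$. When the flow of $\chi$ remains in the domain for complex times $|t|\leq2$, Taylor's formula in $t$ shows that the composition of $Z_2+P$ with the time one map is the sum of its Lie series.

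\section{Normal form near a plane wave}

This section initializes the iteration. Let $I^*=(\rho_*,\varepsilon^2\zeta)$, $\cO_0=\{I^*\}$, $\tau_0=1.001$ and $\kappa=\rho f'(\rho)$. The matrix $\Tpw$ is defined in Section \ref{sub:Tpw} and is evaluated at $\rho_*$.

\begin{proposition}\label{prop:init}
There are a symplectic map $\phi_0$ and a Hamiltonian $P_0$ in the frame $(\cS_0,W,L_0,\cO_0)$ such that $H\circ\phi_0=Z_2+P_0$ and the following holds.
\begin{itemize}
\item[(i)] The map $\phi_0$ is injective and holomorphic on the $r_1$-neighborhood of the admissible points, in $E$ and in $H^s$. The differentials of $\phi_0^{\pm1}$ are bounded by $2$. At real points of the neighborhood in $E$ and of its image, $\|\phi_0^{\pm1}(z)-z\|_{\sm,p}\leq C_*\rho_*\|z\|_{\sm,p}$ for all tame weights.
\item[(ii)] We have $\|P_0\|_{\tau_0}\leq\frac12$ and $\|\Pbad P_0\|_{\tau_0}\leq r_0^{6b}$. On $\cO_0(1.01)$, $\|\lambda^{(0)}\|_\cA\leq\frac12$ and $|\lambda^{(0)}_j-\kappa(\rho_*)|\leq C_*\rho_*^2$ for all $j\in\cZ$.
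\item[(iii)] At admissible points, $|k\cdot\omega^{(0)}|\geq2\gamma_1$ for all $k\in\cN_1$.
\item[(iv)] At admissible points, $\tn{T^{(0)}-\Tpw-\Tre}\leq\varepsilon$, where $\Tre$ is a fixed matrix such that
\begin{itemize}
\item[(a)] $\|\Tre\|_\cA\leq C_*$, and $\Tre(\ell,j)\neq0$ only if $\ell$ is a zero of a non constant polynomial of $\cQ_1$ of height at most $C_*$;
\item[(b)] $\Tre(\fh_J,j)=0$ unless $|J|<|j|\leq C_*$, or $j=-a$ and $J=\pm a$ with $a\in\cS_0$;
\item[(c)] $|\Tre(\fh_{-a},-a)-4g/3|\leq C_*\rho_*$ for $a\in\cS_0$.
\end{itemize}
\end{itemize}
\end{proposition}

\subsection{Birkhoff normal form}
Let $M=\|v\|_{L^2}^2$. The function $|u|^2-\rho=\sqrt{\rho-M}\,(v+\bar v)+|v|^2-M$ has zero mean. Expanding $\mathsf F$ at $\rho$, we get $H=\mathsf F(\rho)+Z_2+\frac\kappa2\int(v+\bar v)^2+H_3+H_4+\cdots$ with
\begin{equation}\label{eq:H34}
\begin{aligned}
H_3&=g\sqrt\rho\int(v+\bar v)|v|^2+O(\rho^{3/2}),\\
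H_4&=\frac g2\Big(\int|v|^4-M^2-M\int(v+\bar v)^2\Big)+O(\rho).
\end{aligned}
\end{equation}
As in \cite{FGL13}, we set $v_j=z_j\cosh\theta_j-\bar z_{-j}\sinh\theta_j$, where $\tanh2\theta_j=\kappa/(|j|^2+\kappa)$. This is the time one map of a quadratic Hamiltonian, and it turns the quadratic part into $\sum\Omega_jI_j$ with
$$
\Omega_j=\sqrt{|j|^4+2\kappa|j|^2}=|j|^2+\kappa+O(\rho^2|j|^{-2}).
$$
The function $\theta_j$ is analytic in $\kappa|j|^{-2}$, and $|j|^{-2}$ has finite $\cA$ norm. So \eqref{eq:H34} remains true with $z$ instead of $v$, the remainders being measured in the norm $\tn\cdot$. The whole of $H-Z_2$ is a convergent series in the terms $M^n\int v^{q}\bar v^{q'}$. By Lemma \ref{lem:A}, its coefficients grow at most exponentially with the degree in $\cA$. They satisfy $[F]=0$, because $\tilde F(\ell)$ converges as $|\ell|\to\infty$. Thus $H-Z_2$ is a Hamiltonian in a frame with $\cS=\emptyset$, $\cO=\{\rho_*\}$ and $L$ large, independent of $\varepsilon$.

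We call $k$ \emph{balanced} if $\sum k_j=\sum k_j|j|^2=0$ and $\sum_{|j|=R}k_j=0$ for all $R\leq N_1$.

\begin{lemma}\label{lem:bal}
The numbers $|k\cdot\Omega(\rho_*)|$, for $k$ not balanced and $|k|\leq K_1$, are bounded below by a positive constant.
\end{lemma}

\begin{proof}
Consider a sequence with $|k|\leq K_1$ and $k\cdot\Omega\to0$. After extraction $k=k'+k''$, where $k'$ is fixed, the support of $k''$ goes to infinity, and the integers $n_1=\sum k''_j$, $n_2=\sum k''_j|j|^2$ are constant. In the limit, $k'\cdot\Omega+n_1\kappa+n_2=0$. Since $\kappa$ is transcendental, the elements $n^2+2n\kappa$, $n\geq1$, are pairwise non associate primes of $\mathbb Q[\kappa]$. Their square roots and $1$ are therefore independent over $\mathbb Q(\kappa)$. So $n_1=n_2=0$ and $k'$ has zero sum on every sphere, and $k$ is balanced.
\end{proof}

The lower bound persists for complex $\rho$ near $\rho_*$. By Lemma \ref{lem:A}(ii), the projection on balanced monomials is bounded in each degree. Using \eqref{eq:coho} and \eqref{eq:lie}, and increasing $L$, we remove successively the non balanced terms of degree $3,\dots,K_1$. The Hamiltonian becomes
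\begin{equation}\label{eq:BNF}
\mathsf F(\rho)+\sum\Omega_jI_j+Z+R,
\end{equation}
where $Z$ is a polynomial of degrees $4$ to $K_1$ with balanced exponents, and $R$ has degree larger than $K_1$. No cubic monomial is balanced. Hence the quartic part of $Z$ is the balanced part of $\tilde H_4=H_4+\frac12\{H_3,\chi_3\}$, where $\chi_3$ is the generator associated with $H_3$.

\subsection{The twist matrix of the plane wave}\label{sub:Tpw}
We write the integrable part of $\tilde H_4$ as $\frac12\sum\Tpw(\ell,j)I_\ell I_j$. We set
$$
\mathsf T(\ell,j)=-1-\one_{\ell=j}+4\cdot\one_{\ell\neq j}\big(\one_{\ell\cdot j=0}-\one_{\ell\cdot(j-\ell)=0}-\one_{j\cdot(\ell-j)=0}\big).
$$
We denote by $\mathcal E\subset\cZ^2$ the set where a denominator of \eqref{eq:G} vanishes or $\ell\in\{\pm j,\pm2j,\pm j/2\}$.

\begin{lemma}\label{lem:Tpw}
As $\rho\to0$, with constants depending only on $d$ and $f$:
\begin{itemize}
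\item[(i)] The coefficients of $\tilde H_4$ are bounded for $\tn\cdot$, and $\tn{\Tpw-g\mathsf T}=O(\rho)$.
\item[(ii)] There is a function $\mathsf a(j)=\mathsf a_0+\mathsf a_1\rho|j|^{-2}$, with $\mathsf a_0,\mathsf a_1=O(1)$, such that
$$
\big\|\one_{\cZ^2\setminus\mathcal E}\big(\Tpw(\ell,j)-\mathsf a(\ell)-\mathsf a(j)-\rho g^2G(\ell,j)\big)\big\|_\cA=O(\rho^2).
$$
\item[(iii)] If $a,y\in\cZ$ are orthogonal, the coefficient of $z_az_{y-a}\bar z_{-a}\bar z_{y+a}$ in $\tilde H_4$ is $-2g+O(\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B=Vz_xz_y\bar z_{t}+\text{c.c.}$, with distinct indices and divisor $\Delta$, and let $\chi$ be the associated generator. A direct computation gives
\begin{equation}\label{eq:3wave}
\tfrac12\{B,\chi\}=\frac{|V|^2}\Delta(I_xI_y-I_xI_t-I_yI_t).
\end{equation}
In $H_3$ we have $t=x+y$, $V=2g\sqrt\rho\,(1+O(\rho))$ and $\Delta=-2x\cdot y+g\rho+O(\rho^2)$. The monomials $zzz$ have coefficients $O(\rho^{3/2})$ and satisfy $\sfp\neq0$. By Lemma \ref{lem:A}, $\chi_3=\rho^{-1/2}(\chi^0+O(\rho))$ in the norm $\|\cdot\|^*$, where $\chi^0$ is independent of $\rho$ and is supported on the triples with $x\perp y$. By Proposition \ref{prop:poisson}, applied with $\rho$ frozen, $\tilde H_4$ equals its limit at $\rho=0$ up to $O(\rho)$.

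In this limit, the integrable part of $H_4$ is $-\frac g2\big((\sum I_j)^2+\sum I_j^2\big)$, and each triple with $x\perp y$ contributes \eqref{eq:3wave} with $|V|^2/\Delta=4g$. There is no other integrable term, because by conservation of momentum no cubic monomial contains a factor $I_j$. This proves (i).

For (iii), $H_4$ contributes $2g$. The only triples with $\sfp=0$ which can produce this monomial are those of $Vz_yU+\text{c.c.}$, where $U=z_a\bar z_{y+a}+z_{-a}\bar z_{y-a}$. Contracting $z_y$ gives $-4g|U|^2$ in the limit. The total is $2g-4g$.

For (ii), let $(\ell,j)\notin\mathcal E$. The coefficient of $I_\ell I_j$ in $H_4$ is a fixed analytic function of $(\rho,\theta_\ell,\theta_j)$, symmetric in the last two variables. So it equals $\mathsf a(\ell)+\mathsf a(j)+O(\rho^2)$. By \eqref{eq:3wave}, the monomials $z_\ell z_{j-\ell}\bar z_j$, $z_jz_{\ell-j}\bar z_\ell$ and $z_\ell z_j\bar z_{\ell+j}$ give the three terms of $\rho g^2G$, up to $O(\rho^2)$. The monomial $z_\ell z_jz_{-\ell-j}$ gives $O(\rho^3)$. These remainders are bounded in $\cA$ by Lemma \ref{lem:A}.
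\end{proof}

\subsection{The first tangential sites}

\begin{lemma}\label{lem:S0}
There is a finite set $\cS_0\subset\cZ$, contained in the zero set of no non zero polynomial of degree at most $22K_1$, whose elements have distinct lengths, are pairwise non parallel, and satisfy
\begin{equation}\label{eq:S0}
2a\cdot y\neq|y|^2\qquad\text{if }a,t\in\cS_0,\quad|t|<|a|,\quad y\in\cZ,\quad|y|\leq2|t|.
\end{equation}
\end{lemma}

\begin{proof}
We add points of increasing length. As long as a non zero polynomial of degree at most $22K_1$ vanishes on the points already chosen, we take the next one outside its zero set and outside the finitely many forbidden lines and hyperplanes. The dimension of the space of such polynomials decreases each time.
\end{proof}

Let $\mathcal R$ be the set of the balanced $k$ with $|k|\leq K_1$, $k|_{\cS_1}\neq0$ and $\sum_{j\notin\cS_1}|k_j|\leq3$. Outside $\cS_1$ such a $k$ is $0$ or $e_x-e_{x'}$ with $|x|=|x'|$. So it has zero sum on every sphere, and $k\cdot\Omega=0$ for all $\rho$.

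\begin{lemma}\label{lem:zeta}
If $\rho_*$ is small enough, there are vectors $\zeta$ arbitrarily close to $\zeta^*$ such that
$$\inf_{k\in\mathcal R}\Big|\sum_{a\in\cS_0}\zeta_a(\Tpw k)(a)\Big|>0.$$
\end{lemma}

\begin{proof}
Let $V(k)=((\Tpw k)(a))_{a\in\cS_0}$. We claim that $\inf_{\mathcal R}|V(k)|>0$ for $\rho$ small. Otherwise $V(k)/\rho\to0$ along a sequence with $\rho\to0$ and $k\in\mathcal R$. After extraction $k=k'+k''$, where $k'\neq0$ is fixed, and either $k''=0$ or $k''=e_x-e_{x'}$ with $x,x'$ going to infinity in limiting directions $\vartheta,\vartheta'$. The rational function $\Gamma=\sum_jk_j'G(\cdot,j)$ is not zero: since $d\geq2$, exactly one of its fractions is singular at a generic point of the sphere of diameter $[0,j]$, for $j\in\operatorname{supp}k'$. The zeros of $\Gamma$, the sets $\{\ell\ |\ (\ell,j)\in\mathcal E\}$ for $j\in\operatorname{supp}k'$, and the hyperplanes $\vartheta^\perp,\vartheta'^\perp$ all lie in the zero set of one non zero polynomial of degree at most $22K_1$. Choose $a\in\cS_0$ outside it. By Lemma \ref{lem:Tpw}(ii), in which the terms $\mathsf a$ cancel, $(\Tpw k)(a)/\rho\to g^2\Gamma(a)\neq0$. This is a contradiction.

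Now fix $\rho_*$. There are finitely many possibilities for $k|_{\cS_1}$. For each of them, $V(k)$ varies by $O(\epsilon_i)$ when $(x,x')$ ranges over a set $U_i$ of Lemma \ref{lem:cover}. So the set of the $\zeta\in(1,2)^{\cS_0}$ with $\inf_{\mathcal R}|\zeta\cdot V(k)|<\gamma$ is covered by slabs of total width $O(\gamma^{c_0})$. Thus almost every $\zeta$ is suitable.
\end{proof}

\subsection{Proof of Proposition \ref{prop:init}}
\subsubsection*{Step 1: the bad terms}
We open $\cS_0$ in \eqref{eq:BNF}. By Lemma \ref{lem:open}, the norm of $R$ is $O(\varepsilon^{K_1/3})$, hence at most $r_0^{7b}$. The contribution of $R$ to all the estimates below is negligible, so we leave it aside. The coefficients of $Z$ are polynomials in $(I_a)_{a\in\cS_0}$. On $\cO_0(1)$ the frequencies and the twist matrix are
\begin{equation}\label{eq:om0}
\omega_j=\Omega_j(\rho)+\varepsilon^2\sum_{a\in\cS_0}\zeta_a\Tpw(a,j)+O(\varepsilon^4),\qquad T=\Tpw+O(\varepsilon^2),
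\end{equation}
in the norms $\|\cdot\|_\cA$ and $\tn\cdot$. By Lemmas \ref{lem:bal} and \ref{lem:zeta}, there is $c>0$ independent of $\varepsilon$ such that
\begin{equation}\label{eq:nr0}
|k\cdot\omega|\geq c\,\varepsilon^2\qquad\text{for all }k\in\cN_1\cup\mathcal R.
\end{equation}

Let $k$ be the exponent of a term of $\Pbad Z$. Set $n_0=\sum_{\cS_0}|k_a|$ and $n_1=|k|-n_0\leq3$. Since $k$ is balanced and the points of $\cS_0$ have distinct lengths, $n_0\leq n_1$ and $n_0+n_1$ is even. The case $n_0+n_1=2$ contradicts zero momentum. If $n_0=n_1=2$, zero momentum reads either $2a=a'+a''$ with $|a|=|a'|=|a''|$, or $a-a'=\pm(t-t')$ with $a\neq t$ in $\cS_0$, $|a'|=|a|$, $|t'|=|t|$. The first relation is excluded by strict convexity and the second one by \eqref{eq:S0}. Hence $n_1=3$, $k\in\mathcal R$, and $B=\Pbad Z$ is homogeneous of degree three. Either $n_0=3$, which leaves finitely many $k$, or $\pm k$ is a \emph{rectangle}
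\begin{equation}\label{eq:rect}
e_a+e_x-e_{a'}-e_{x'},\qquad a\in\cS_0,\quad|a'|=|a|,\quad x'=x+a-a',\quad|x'|=|x|,
\end{equation}
with four distinct vertices and $a',x,x'\notin\cS_0$.

\subsubsection*{Step 2: their removal}
Let $\chi$ be the generator associated with $B$. By \eqref{eq:coho} and \eqref{eq:nr0}, $\|\chi\|_1^*=O(\varepsilon^{-4}r_0^3)\leq r_0^{2.9}$. So the Lie series converges by \eqref{eq:lie}, and it defines $P_0$. Each bracket with $\chi$ raises the degree. Hence the terms of degree at most two are unchanged and $B$ disappears. The terms of degree four are modified by $\frac12\{B,\chi\}$, the bracket being taken in the normal variables only. This gives (ii), and (iii) follows from \eqref{eq:nr0}.

The map $\phi_0$ is the composition of the linear map, of the Birkhoff flows and of the flow of $\chi$. The first one is $O(\rho_*)$-close to the identity. The others are estimated by Lemma \ref{lem:vf}, \eqref{eq:adm} and Cauchy's inequality, on balls of radii $e^{-1.1L}$ and $r_0^{1.1}$. For the differential of the last flow, we also use that it is the identity where the normal variables vanish. This gives (i).

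\subsubsection*{Step 3: the new twist matrix}
By Cauchy's inequality, $T^{(0)}$ varies by at most $r_1$ between admissible points. So we work at $I^*$. The exponents with $n_0=3$ change finitely many entries by $O(\varepsilon^4)$. By \eqref{eq:3wave}, a rectangle $k$ whose monomial has coefficient $c_k$ contributes
$$
\frac{\varepsilon^2\zeta_a|c_k|^2}{k\cdot\omega}\,(I_xI_{a'}+I_xI_{x'}-I_{a'}I_{x'}).
$$
We define $\Tre$ as the matrix of the sum of these terms. By \eqref{eq:om0} and Lemma \ref{lem:Tpw}(i),
\begin{equation}\label{eq:divrect}
\Big|\varepsilon^{-2}k\cdot\omega-g\sum_{t\in\cS_0}\zeta_t(\mathsf Tk)(t)\Big|\leq C_*\rho_* .
\end{equation}
The $(\mathsf Tk)(t)$ are bounded integers and $(\mathsf Tk)(a)$ is odd. Since $\zeta$ is close to $\zeta^*$, it follows that $|k\cdot\omega|\geq\varepsilon^2/C_*$. There are finitely many pairs $(a,a')$, and for each of them $x$ and $x'$ range over hyperplanes. So Lemma \ref{lem:A} gives (a).

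These two hyperplanes are $J\cdot(\ell-J)=0$ with $J=(a'-a)/2$ and $J=(a-a')/2$, and $x-x'$ is bounded. Thus $\Tre(\fh_J,j)\neq0$ requires $j=a'$ and $J=\pm(a'-a)/2$. This gives (b).

Finally let $a'=-a$, and let $x=y-a$, $y\perp a$, run through a generic sequence of $\fh_{-a}$. Then eventually $(\mathsf Tk)(a)=-2-1+1+5=3$. For $t\in\cS_0\setminus\{a\}$, we have $\mathsf T(t,a)=\mathsf T(t,-a)$ by \eqref{eq:S0}, and eventually $\mathsf T(t,x)=\mathsf T(t,x')=-1$ since $t$ is not parallel to $a$. So $(\mathsf Tk)(t)=0$. By \eqref{eq:divrect} and Lemma \ref{lem:Tpw}(iii), the limit of $\Tre(x,-a)$ is $(2g)^2/(3g)$ up to $C_*\rho_*$. This is (c).\qed

\section{The twist condition}

In this section $T$ is any matrix such that
\begin{equation}\label{eq:Tclose}
\tn{T-\Tpw-\Tre}\leq\rho_*^2 .
\end{equation}
In particular $\|T\|_\cA\leq C_*$. The following proposition is the central point of the paper.

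\begin{proposition}\label{prop:twist}
For all $n\geq1$ and $k\in\cN_{n+1}$, there is $\ell\in\cZ$ such that
$$
w(\ell)\leq L_n\qquad\text{and}\qquad|(Tk)(\ell)|\geq r_n .
$$
\end{proposition}

\subsection{Modes on a hyperplane}

\begin{lemma}\label{lem:hyp}
Let $k\neq0$ and $R\geq1$ satisfy $\sum_{|j|\leq R}|k_j|\geq|k|/8$. Then there is $\ell\in\cZ$ with $|\ell|\leq C_*R|k|\log(2|k|)$ and $|(Tk)(\ell)|\geq1/C_*$.
\end{lemma}

\begin{proof}
Let $D_J=(Tk)(\fh_J)-(Tk)(\infty)$. The formula for $\mathsf T$ gives $\mathsf T(\fh_J,j)-\mathsf T(\infty,j)=-4\cdot\one_{J=j}$, and $\Tre(\infty,j)=0$. By Lemma \ref{lem:Tpw}(i) and \eqref{eq:Tclose},
$$
\|D-\mathcal Mk\|_{\ell^1}\leq C_*\rho_*|k|,\qquad\text{where}\quad\mathcal M_{Jj}=-4g\one_{J=j}+\Tre(\fh_J,j).
$$
By Proposition \ref{prop:init}(iv), $\mathcal M$ differs from $-4g\,\mathrm{Id}$ only on a block $X\times X$, with $X=\{|j|\leq C_*\}$. This block is triangular for a suitable ordering and its entries are bounded by $C_*$. Its diagonal entries are $-4g$ or close to $-8g/3$. So its inverse is bounded by $C_*$.

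Let $X'$ be the union of $X$ and of $\{j\in\operatorname{supp}k\ |\ |j|\leq R\}$. For $\rho_*$ small we obtain $\sum_{J\in X'}|D_J|\geq|k|/C_*$, whereas $\#X'\leq C_*|k|$. Hence $|(Tk)(\fh)|\geq1/C_*$ for $\fh=\Z^d$, or for $\fh=\fh_J$ with some $|J|\leq C_*R$. Since $\|Tk\|_{\cA^0}\leq C_*|k|$, we conclude by Lemma \ref{lem:lim}(ii), with $Y$ of order $C_*|k|\log(2|k|)$.
\end{proof}

\subsection{Modes near a sphere}

\begin{lemma}\label{lem:sph}
Let $J\in\operatorname{supp}k$ and $N=|J|\geq C_*$. Assume that $|k|\leq N^{0.01}$ and that $|k_j|\leq3|k_J|\max(1,N/|j|)$ for all $j$. Then there is $\ell\in\cZ$ with $|\ell|\leq2N^{0.95}$ and $|(Tk)(\ell)|\geq\rho_*/N$.
\end{lemma}

\begin{proof}
Let $Q(\ell)=\ell\cdot(J-\ell)$, $M=N^{0.7}$ and $\nu_0=2d+5=\nu/100$. The group $\cQ_2$ has rank $2d+4$, so $\sum_{p\in\cQ_2}|p|^{-\nu_0}<\infty$. Consider the pairs $(p,j)$ with $p\in\cQ_2$, $|p|\leq N^{1/\nu}$, $j\in\operatorname{supp}k$, and $p(\cdot,j)$ not constant. There are $O(N^{0.02})$ of them. Since $|\ell|^2=J\cdot\ell-Q(\ell)$, we can write
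$$
p(\ell,j)=-c_{11}Q(\ell)+x\cdot\ell+c',\qquad x=c_{11}J+c_{12}j+m_1\in\Z^d .
$$
The pair is of \emph{type I} if $x\neq0$, and of \emph{type II} otherwise. For type II we have $c_{11}\neq0$, hence $c_{12}\neq0$ because $|m_1|<N/2$. So $j$ is determined by $p$, $|j|\geq N/(2|p|)$, and $|k_j|\leq6|p||k_J|$.

\subsubsection*{Step 1: choice of a sphere}
If $c_1=c_1(d)>0$ is small, there is $t\in[M,2M]$ such that $|t-c'/c_{11}|\geq2c_1M|p|^{-\nu_0}$ for all pairs of type II. Indeed the excluded intervals have total length less than $M$. The sphere $\Sigma=\{Q=t\}\subset\R^d$ has radius $N/2+O(1)$ and passes at distance less than $1$ from the origin.

\subsubsection*{Step 2: choice of a lattice point}
The cap $\Sigma\cap\{|\ell|\leq N^{0.95}\}$ has area of order $N^{0.95(d-1)}$. A slab of width $6N^{0.85}$ cuts $\Sigma$ along a zone of geodesic width $O(\sqrt{N\cdot N^{0.85}})=O(N^{0.925})$. It therefore covers a fraction $O(N^{-0.025})$ of the cap. Hence some point of the cap is at distance at least $3N^{0.85}$ from all the hyperplanes $x\cdot\ell+c'=0$ of type I. By Lemma \ref{lem:lattice}, there is $\ell\in\Z^d$ at distance $O(N^{2/3})$ from this point such that $|Q(\ell)-t|=O(N^{2/3})$. For $N$ large, this last error is at most $c_1N^{0.69}\leq c_1M|p|^{-\nu_0}$. Since $|x|\geq1$ for type I, we get
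\begin{equation}\label{eq:types}
|p(\ell,j)|\geq N^{0.85}\quad\text{(type I)},\qquad|p(\ell,j)|\geq c_1M|p|^{-\nu_0}\quad\text{(type II)}.
\end{equation}

\subsubsection*{Step 3: the errors}
Polynomials of height larger than $N^{1/\nu}$ satisfy $|p|^{-\nu}\leq1/N$. So by Lemma \ref{lem:lim}(i) and \eqref{eq:types}, for any function $F$ of two indices,
\begin{align*}
\sum_j|k_j||F(\ell,j)-F(\infty,j)|&\leq\|F\|_\cA\Big(|k|N^{-0.85}+\frac{6|k_J|}{c_1M}\sum_{p\in\cQ_2}|p|^{1+\nu_0-\nu}\Big)\\
&\leq C_*\|F\|_\cA\frac{|k_J|}M .
\end{align*}
We apply this to the remainders in Lemma \ref{lem:Tpw}(ii) and in \eqref{eq:Tclose}.

\subsubsection*{Step 4: the main term}
By \eqref{eq:types}, no non constant polynomial $p(\cdot,j)$ of bounded height vanishes at $\ell$. Hence $\ell\neq0$, $(\ell,j)\notin\mathcal E$ and $\Tre(\ell,j)=0$ for $j\in\operatorname{supp}k$. The polynomial $|\ell|^2$ is of type I. So are all the denominators of the $G(\ell,j)$, except $\ell\cdot(J-\ell)$. Therefore
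$$
\Big|(Tk)(\ell)-(Tk)(\infty)-\frac{2\rho_*g^2k_J}{Q(\ell)}\Big|\leq C_*\rho_*N^{-0.84}+C_*\rho_*^2\frac{|k_J|}M .
$$
For $N\geq C_*$ and $\rho_*$ small, $(Tk)(\ell)-(Tk)(\infty)$ has the sign of $k_J$ and modulus at least $\rho_*g^2/(2M)$. The same construction with $t\in[-2M,-M]$ gives a point $\ell'$ where it has the opposite sign. One of $\ell,\ell'$ is suitable.
\end{proof}

\subsection{Proof of Proposition \ref{prop:twist}}
Let $N=N_{n+1}$, $k'=k|_{\cS_{n+1}}$ and $\Theta=2/\delta_{n+1}$. We have $|k|\leq4|k'|$ and $\Theta\leq C_*(\log N)^2$. By construction $W_j\geq\frac{1-\beta}{3b}w(j)$ for all $j$. With \eqref{eq:w}, this gives $W_j\geq(|j|/N)^\alpha L_{n+1}$ on $\cS_{n+1}$, whence
\begin{equation}\label{eq:kalpha}
\sum_j|k_j'||j|^\alpha\leq\Theta N^\alpha .
\end{equation}
Let $J$ maximize $|k'_j||j|$. We distinguish three cases.
\begin{itemize}
\item If $|k'|\geq N^{0.001}$, then by \eqref{eq:kalpha} half of $|k'|$ is carried by $|j|\leq R=N(2\Theta/|k'|)^{1/\alpha}$. Lemma \ref{lem:hyp} gives $|\ell|\leq C_*N\Theta^{1/\alpha}|k'|^{1-1/\alpha}\log(8|k'|)$.
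\item If $|k'|<N^{0.001}$ and $|J|\leq N^{1/2}$, then $k'$ is supported in $|j|\leq N^{0.501}$. Lemma \ref{lem:hyp} gives $|\ell|\leq N^{0.6}$.
\item If $|k'|<N^{0.001}$ and $|J|>N^{1/2}$, then Lemma \ref{lem:sph} applies and gives $|\ell|\leq2N^{0.95}$.
\end{itemize}
Since $\alpha<1$ and $N\geq N_1$ is large, in all cases $|\ell|\leq N^{1-c}$ for some $c=c(\alpha)>0$. By \eqref{eq:w},
$$
w(\ell)\leq N_1^{-c\alpha/2}\,\frac{3b^2}{1-\beta}\,L_n\leq L_n .
$$
In all cases we also have $|(Tk)(\ell)|\geq\rho_*/N\geq r_n$.\qed

\section{The loop}

Let $\tau_n=\tau_{n-1}+12b\delta_n$, so that $\tau_n<1.005$. The induction hypothesis $(\mathrm H_n)$ is the following. The set $\cO_n$ consists of actions $(\rho,(|z_j|^2)_{j\in\cS_n})$ of admissible points, and $P_n$ is a Hamiltonian in the frame $(\cS_n,W,L_n,\cO_n)$ such that
$$
\|P_n\|_{\tau_n}\leq1-r_n,\qquad\|\Pbad P_n\|_{\tau_n}\leq r_n^{6b},
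$$
$$
\|\lambda^{(n)}-\lambda^{(0)}\|_\cA+\tn{T^{(n)}-T^{(0)}}\leq r_1+\dots+r_n\quad\text{on }\cO_n(1.01).
$$
Here and below, a function of $I$ is evaluated on the components on which it depends. Proposition \ref{prop:init} gives $(\mathrm H_0)$. Under $(\mathrm H_n)$, the matrix $T^{(n)}$ satisfies \eqref{eq:Tclose} at admissible points.

\begin{proposition}\label{prop:loop}
Assume $(\mathrm H_n)$ and set $r=r_{n+1}$. Let $\cO_{n+1}$ be a set of actions of admissible points such that $\cO_{n+1}(1)$ projects into $\cO_n(1.01)$ and
\begin{equation}\label{eq:nr}
\forall I\in\cO_{n+1},\ \forall k\in\cN_{n+1},\qquad|k\cdot\omega^{(n)}(I)|\geq2\gamma_{n+1}.
\end{equation}
Then there are a Hamiltonian $P_{n+1}$ satisfying $(\mathrm H_{n+1})$ and a symplectic map $\phi_{n+1}$ such that:
\begin{itemize}
\item[(i)] On $\cO_{n+1}(1.01)$,
$$|\partial_\rho h^{(n+1)}-\partial_\rho h^{(n)}|+\|\lambda^{(n+1)}-\lambda^{(n)}\|_\cA+\tn{T^{(n+1)}-T^{(n)}}\leq r.$$
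\item[(ii)] Consider the complex ball of radius $r^{1.1}$, in $E$ or in $H^s$, around an admissible point with actions in $\cO_{n+1}$. On this ball the maps $\phi_{n+1}^{\pm1}-\mathrm{Id}$ are holomorphic and bounded by $r^{1.8}$, and $(Z_2+P_n)\circ\phi_{n+1}=Z_2+P_{n+1}$.
\item[(iii)] At the real points of the ball in $E$, $\|\phi_{n+1}^{\pm1}(z)-z\|_{\sm,p}\leq r\|z\|_{\sm,p}$ for all tame weights.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: opening.} We pass to the frame $(\cS_{n+1},W,L_{n+1},\cO_{n+1})$. Since $b\geq1000$, Lemma \ref{lem:open} gives a factor $r^{0.99}$ per degree. We write $P_n=Y+F_0$, where $Y$ comes from $\Pi_{\mathrm{nor}}P_n$. Then $\|F_0\|_{\tau_n}\leq r^{3.96}+r^6$ and
$$
Y=h^{(n)}+\sum_{j\in\cS_{n+1}\setminus\cS_n}\lambda_j^{(n)}I_j+\sum_{j\notin\cS_{n+1}}\lambda_j^{(n)}|z_j|^2 .
$$
By \eqref{eq:cauchy}, the derivatives of $\lambda^{(n)}$ are bounded by $r_n^{-5}\leq r^{-0.005}$. So on each polydisc of $\cO_{n+1}(1)$, the frequencies $\tilde\omega$ of $Z_2+Y$ differ by at most $r^{0.9}$ from the value of $\omega^{(n)}$ at the center. By \eqref{eq:nr}, $|k\cdot\tilde\omega|\geq\gamma_{n+1}$ for $k\in\cN_{n+1}$.

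The same bound holds if $k\neq0$ has zero momentum, vanishes on $\cS_{n+1}$ and satisfies $|k|\leq3$. Indeed $1\leq|\sum k_j|\leq3$ in that case, and $k\cdot\tilde\omega\in\Z+\kappa(\rho_*)\sum k_j+O(\rho_*^2)$.

\medskip

\emph{Step 2: $6b$ steps of Birkhoff normal form.} Let $\delta=\delta_{n+1}$. Suppose that after $i$ steps the Hamiltonian is $Z_2+Y+F_i$ and that, with $\tau=\tau_n+2i\delta$,
$$
\|F_i\|_\tau\leq r^{3.95},\qquad\|\Pbad F_i\|_\tau\leq\beta_i:=r^{3.955+1.8i}.
$$
Let $B$ be the part of $\Pbad F_i$ with $|\bm|_W\leq2L_{n+1}/\delta$. It has order $K_{n+1}$, and $\|\Pbad F_i-B\|_{\tau+\delta}\leq r^2\beta_i$. By \eqref{eq:coho}, the generator $\chi$ associated with $B$ and $\tilde\omega$ satisfies $\|\chi\|_\tau^*\leq r^{-0.03}\beta_i$. We have
$$
\{Z_2+Y,\chi\}=-B+R,\qquad R=\sum_{\ell\in\cS_n}\Big(\sum_{j\notin\cS_{n+1}}\partial_{I_\ell}\lambda_j^{(n)}|z_j|^2\Big)\{I_\ell,\chi\}.
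$$
The norm is submultiplicative (see Appendix \ref{app:poisson}), so $\|R\|_\tau\leq r^{1.9}\beta_i$. The time one map of $\chi$ transforms the Hamiltonian into $Z_2+Y+F_{i+1}$, where
$$
F_{i+1}=F_i-B+R+\sum_{m\geq1}\mathrm{ad}_\chi^m\Big(\frac{F_i}{m!}+\frac{R-B}{(m+1)!}\Big).
$$
The ratio in \eqref{eq:lie} is at most $r^{-2.06}\beta_i$. Hence
\begin{equation}\label{eq:step}
\|F_{i+1}-F_i+B\|_{\tau+2\delta}\leq r^{1.85}\beta_i .
\end{equation}
Thus $\|\Pbad F_{i+1}\|_{\tau+2\delta}\leq\beta_{i+1}$, and $\|F_{i+1}\|_{\tau+2\delta}\leq\|F_0\|_{\tau_n}+2\sum_{i'\leq i}\beta_{i'}\leq r^{3.95}$.

We set $P_{n+1}=Y+F_{6b}$. It satisfies the two norm bounds of $(\mathrm H_{n+1})$. We define $\phi_{n+1}$ as the composition of the $6b$ flows. By \eqref{eq:adm}, Lemma \ref{lem:vf} applies on the balls of radius $2r^{1.1}$, and it bounds each vector field by $r^{1.89}\|z\|$. This gives (ii) and (iii).

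\medskip

\emph{Step 3: frequencies and twist.} The Hamiltonians $B$ have no integrable term. By \eqref{eq:step} and \eqref{eq:cauchy}, Step 2 changes $\partial_\rho h$, $\lambda$ and $T$ by at most $r^{1.7}$. It remains to see the effect of Step 1.

Consider the entries of $T$ with exactly $e\in\{0,1,2\}$ indices outside $\cS_n$. The terms of $P_n$ of degree $2e$ in the old frame contribute exactly $T^{(n)}$. The other contributions come from degrees at least $2e+2$. To estimate them, we first take the $2-e$ derivatives in the old actions, which costs at most $r^{-0.005}$. We then open the new sites, which gives $r^{0.99(2e+2)}$. The last $e$ derivatives cost $r^{-2.02e}$, up to a power of $N_{n+1}$. The result is at most $r^{1.8}$. The same argument applies to $\lambda$ and $\partial_\rho h$. This proves (i) and completes $(\mathrm H_{n+1})$.
\end{proof}

\section{Extraction of the initial data}\label{sec:meas}

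\subsection{The box and the good sets}
Let $(\rho_*,v^*)=\phi_0(\rho_*,z^*)$ and let $\cG_1$ be the compact set
$$
\cG_1=\big\{(\rho,v)\ \big|\ |\rho-\rho_*|\leq r_1^3,\quad\forall j\in\cZ,\ |v_j-v_j^*|\leq\varrho_j:=r_1^3\langle j\rangle^{-2d}e^{-w(j)}\big\}.
$$
By Proposition \ref{prop:init}(i), $|v_j^*|\leq\frac12e^{-|j|^\alpha}$. Moreover $\varrho_je^{|j|^\alpha}$ grows faster than any power of $|j|$, because $\beta<1$. So the variables $v_j=X_je^{-|j|^\alpha}$ satisfy all the conditions defining $\cG_1$ with positive probability. We denote by $\mathbf P$ their law conditioned on this event. It is a product measure. By our assumptions on the $X_j$, its $j$-th factor has a density bounded by
\begin{equation}\label{eq:dens}
C\langle j\rangle^{C}\max(e^{2|j|^\alpha},\varrho_j^{-2})\leq r_1^{-6}e^{3w(j)/\beta}.
\end{equation}

On $\cG_1$ we set $z^{(0)}=\phi_0^{-1}(v)$, so that $\|z^{(0)}-z^*\|_E\leq r_1^2$. We now define decreasing compact sets $\cG_n$ and maps $z^{(n)}$ on $\cG_n$. Given $\cG_{n+1}$, $n\geq 0$, we let $\cO_{n+1}$ be the set of the actions of the points $(\rho,z^{(n)})$ coming from $\cG_{n+1}$. We apply Proposition \ref{prop:loop} and set $z^{(n+1)}=\phi_{n+1}^{-1}(z^{(n)})$. Given $z^{(n)}$ on $\cG_n$, $n\geq1$, we let $\cG_{n+1}$ be the subset of $\cG_n$ where
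\begin{align}
|z^{(n)}_\ell|&\geq r_n^{A}&&\text{for all $\ell\in\cZ$ with }w(\ell)\leq L_n,\label{eq:G1}\\
|k\cdot\omega^{(n)}(\rho,z^{(n)})|&\geq2\gamma_{n+1}&&\text{for all }k\in\cN_{n+1}.\label{eq:G2}
\end{align}
The constant $A=A(\alpha)$ is fixed below.

This construction is legitimate. The bounds $\|z^{(n+1)}-z^{(n)}\|_E\leq r_{n+1}^{1.8}$ show that all the points $(\rho,z^{(n)})$ are admissible. Together with \eqref{eq:adm}, they show that $\cO_{n+1}(1)$ projects into $\cO_n(1.01)$. Condition \eqref{eq:nr} is Proposition \ref{prop:init}(iii) if $n=0$, and it is \eqref{eq:G2} otherwise.

\begin{proposition}\label{prop:meas}
For all $n\geq1$ and all $\rho$, we have $\mathbf P\{v\ |\ (\rho,v)\in\cG_n\setminus\cG_{n+1}\}\leq2r_n$.
\end{proposition}

\subsection{A sublevel estimate}
We fix $\rho$ and $n\geq1$, and we write $r=r_n$. By Propositions \ref{prop:init} and \ref{prop:loop}, the map $v\mapsto z^{(n)}$ is holomorphic on the ball of radius $r^2$ around each point of $\cG_n$, in $E$ and in $H^s$. Its differential and the inverse of its differential are bounded by $4$.

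\begin{lemma}\label{lem:sub}
Let $F$ be holomorphic and bounded by $r^{-3}$ on these balls, and real at real points. For $a\geq1$ there is a constant $C(a,\alpha)$, depending only on $a$ and $\alpha$, such that for all $t\in\R$ and $\epsilon>0$,
$$
\mathbf P\big\{v\ \big|\ (\rho,v)\in\cG_n,\quad\|\mathrm dF(v)\|_{E^*}\geq r^a,\quad|F(v)-t|\leq\epsilon\big\}\leq\epsilon\,r^{-C(a,\alpha)}.
$$
\end{lemma}

\begin{proof}
The space $E$ is a weighted $\ell^1$ space. So at such a point there is a unit vector $\mathsf e$ of $E$, directed along the real or imaginary axis of one mode $j$, with $|\mathrm dF(v)\mathsf e|\geq r^a/2$. Cauchy's inequality in $H^s$ gives $|\mathrm dF(v)\mathsf e|\leq r^{-5}\langle j\rangle^se^{-w(j)}\leq r^{-5}e^{-w(j)/2}$. Hence $w(j)\leq(2a+12)L_n$, which leaves at most $r^{-1}$ choices for $\mathsf e$.

Fix $\mathsf e$ and a line parallel to it. The box meets this line along a segment of length at most $1$, which we cut into intervals of length $r^{a+8}$. If an interval contains one of the points associated with $\mathsf e$, then $|\partial_{\mathsf e}^2F|\leq Cr^{-7}$ on it, so that $|\partial_{\mathsf e}F|\geq r^a/4$ on it. Thus these points have linear measure $O(\epsilon r^{-2a-8})$. We conclude by Fubini's theorem and \eqref{eq:dens}, since $r_1\geq r$.
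\end{proof}

\subsection{Proof of Proposition \ref{prop:meas}}
If $w(\ell)\leq L_n$, the function $F=\operatorname{Re}z_\ell^{(n)}$ satisfies $\|\mathrm dF\|_{E^*}\geq e^{-w(\ell)}/4\geq r^2$. There are at most $r^{-1}$ such modes. So with $A=C(2,\alpha)+2$, condition \eqref{eq:G1} fails with probability at most $r$.

Assume now that \eqref{eq:G1} holds. Let $k\in\cN_{n+1}$ and $F=k\cdot\lambda^{(n)}(\rho,z^{(n)})$. The mode $\ell$ given by Proposition \ref{prop:twist} belongs to $\cS_n$, and $\partial_{I_\ell}(k\cdot\lambda^{(n)})=(T^{(n)}k)(\ell)$. Therefore
$$
\|\mathrm dF\|_{E^*}\geq\tfrac14e^{-w(\ell)}\,2|z_\ell^{(n)}|\,|(T^{(n)}k)(\ell)|\geq r^{A+3}.
$$
By Lemma \ref{lem:sub}, with $A'=C(A+3,\alpha)$,
\begin{equation}\label{eq:onek}
\mathbf P\big\{(\rho,v)\in\cG_n,\ \eqref{eq:G1}\text{ holds and }|k\cdot\omega^{(n)}|\leq\epsilon\big\}\leq\epsilon\,r^{-A'}.
\end{equation}
The constants $A$ and $A'$ depend only on $\alpha$. We choose $b\geq1000$ such that $b>A$ and $c_0b/100\geq A'+4$.

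The set $\cN_{n+1}$ is infinite, and we use Lemma \ref{lem:cover} to sum over it. Write $k=k'+\sum_{a\leq q}\sigma_ae_{j_a}$, where $k'=k|_{\cS_{n+1}}$, $q\leq3$ and $j_a\notin\cS_{n+1}$. By \eqref{eq:kalpha}, $\sum|k_j'||j|^\alpha\leq X:=C_*n^2L_n$. For any $t\in(0,1)$, the number of such $k'$ is at most
$$
e^{tX}\prod_{j\in\cZ}\coth(t|j|^\alpha/2)\leq\exp(tX+C_*t^{-d/\alpha}).
$$
Optimizing in $t$, we get $\exp(C_*X^{d/(d+\alpha)})$. So there are at most $r^{-1}$ choices for $(k',q,\sigma)$.

Fix one of them, and take the partition of Lemma \ref{lem:cover} with $\gamma=\gamma_{n+1}$. Then $\sum\epsilon_i\leq Cr^{A'+4}$. In each $U_i$ containing a tuple of modes outside $\cS_{n+1}$, choose one such tuple, and let $k^i\in\cN_{n+1}$ be the corresponding exponent. Suppose that $|k\cdot\omega^{(n)}|<2\gamma_{n+1}$ for an exponent $k$ whose tuple lies in $U_i$. Then $\sfp(k)=O(K_{n+1})$. By Lemma \ref{lem:A}(ii), the indicator function of the tuples giving this value to $\sfp$ has norm at most $r^{-1}<1/\epsilon_i$. So it is constant on $U_i$, that is $\sfp(k^i)=\sfp(k)$. Since $\|\lambda^{(n)}\|_\cA\leq1$, we get $|k^i\cdot\omega^{(n)}|\leq5\epsilon_i$.

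By \eqref{eq:onek}, the probability that \eqref{eq:G1} holds and \eqref{eq:G2} fails is thus at most $r^{-1}\cdot5Cr^{A'+4}\cdot r^{-A'}\leq r$.\qed

\section{Proof of the main theorem}

\subsection{The set $\mathcal K$}
Let $\cG_\infty=\bigcap\cG_n$ and $\mathcal K=\{\mathcal C(\rho,\varphi,v)\ |\ (\rho,v)\in\cG_\infty,\ \varphi\in\T\}$. It is a compact subset of $H^s$, of size $O(\sqrt{\rho_*})$. By Proposition \ref{prop:meas}, each section of $\cG_\infty$ with $|\rho-\rho_*|\leq r_1^3$ has $\mathbf P$-measure at least $1-3r_1$.

Under $\mu$, by rotation invariance, $v=e^{-\ic\varphi}(u_j)_{j\neq0}$ is independent of $u_0$ and has the law of $(u_j)_{j\neq0}$. Given $v$ in the box, $\rho=|u_0|^2+\|v\|_{L^2}^2$ has a density bounded below near $\rho_*$. By Fubini's theorem, $\mu(\mathcal K)>0$.

\subsection{Convergence of the changes of variables}
Fix $u^0=\mathcal C(\rho,\varphi^0,v^0)\in\mathcal K$. The points $z^{(n)}$ converge in $E$ to an admissible point $z^\infty$, and $\|z^\infty-z^{(n)}\|_E\leq2r_{n+1}^{1.8}$. By \eqref{eq:G1} and $b>A$, no coordinate of $z^\infty$ vanishes. Let
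$$
\mathbf T=\{(\rho,\varphi,z)\ |\ \varphi\in\T,\quad\forall j\in\cZ,\ |z_j|=|z_j^\infty|\}.
$$
Then $\mathcal C(\mathbf T)$ is a straight torus $\mathbf T_\xi$ with $\xi_j>0$ for all $j\in\Z^d$.

Every point of $\mathbf T$ is within $2r_n^{1.8}$ of an admissible point with actions in $\cO_n$, obtained by rotating the phases of $z^{(n-1)}$. So Proposition \ref{prop:loop}(ii) applies on the complex $\frac14r_n^{1.1}$-neighborhood $\mathcal U_n$ of $\mathbf T$ in $H^s$. There we have $\|\mathrm d\phi_n-\mathrm{Id}\|\leq r_n^{0.6}$, and $\phi_{n+1}(\mathcal U_{n+1})\subset\mathcal U_n$. Hence $\Phi_n=\phi_1\circ\dots\circ\phi_n$ is holomorphic on $\mathcal U_n$, with $\|\mathrm d\Phi_n\|\leq2$. Setting $\Phi_0=\mathrm{Id}$, the difference $D_n=\Phi_n-\Phi_{n-1}$ is bounded by $2r_n^{1.8}$ on $\mathcal U_n$.

We conclude by a H\"older estimate, as in \cite[Section 8]{BP26}. Let $x,x'\in\mathbf T$ be at distance $h$. We use Cauchy's inequalities if $h\leq r_n^{1.1}/8$, and the triangle inequality otherwise. We get $\|\mathrm dD_n(x)\|\leq Cr_n^{0.7}$ and
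$$
\|D_n(x')-D_n(x)\|\leq Cr_n^{0.7}h,\qquad\|D_n(x')-D_n(x)-\mathrm dD_n(x)(x'-x)\|\leq Cr_n^{0.15}h^{3/2}.
$$
So $\Phi_n$ converges uniformly on $\mathbf T$ to a bi-Lipschitz map $\Phi$, and $\mathrm d\Phi_n$ converges uniformly to a derivative $D\Phi$ of $\Phi$. This derivative is continuous and symplectic, and it is invertible since it is close to the identity. Therefore
$$
\Psi=\mathcal C\circ\phi_0\circ\Phi\circ\mathcal C^{-1}
$$
is a symplectic deformation of $\mathbf T_\xi$. Since $\Phi_n(z^{(n)})=z^{(0)}$, and since all the maps commute with the translations in $\varphi$, its image $\mathcal T$ contains $u^0$.

\subsection{The dynamics on the torus}
By Proposition \ref{prop:loop}(i), the values on $\mathbf T$ of $\partial_\rho h^{(n)}$ and $\omega_j^{(n)}$ converge, uniformly in $j$. We call the limits $\varpi_0$ and $\omega_j$, and we set $\varpi_j=\varpi_0+\omega_j$. Then $\varpi_j-|j|^2=O(\rho_*)$.

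At the points of $\mathbf T$, the variables outside $\cS_n$ have $\ell^1$ norm at most $r_{n+1}^{3/2}$. So by Cauchy's inequality, the differentials there of $\Pbad P_n$ and of the terms of $P_n$ of degree at least two tend to zero. We differentiate the identity $H\circ\phi_0\circ\Phi_n=Z_2+P_n$ at $x\in\mathbf T$ and let $n\to\infty$. We obtain
$$
\mathrm d(H\circ\phi_0)(\Phi(x))\circ D\Phi(x)=\varpi_0\,\mathrm d\rho+\sum_{j\in\cZ}\omega_j\,\mathrm dI_j .
$$
Since $D\Phi(x)$ is symplectic and invertible, this means that $D\Psi$ sends the vector field $(-\ic\varpi_jv_j)_j$ on $\mathbf T_\xi$ to the vector field of \eqref{eq:NLS}. The linear flow on $\mathbf T_\xi$ is $C^1$ in $H^s$, because $z^\infty\in E$. Point (i) follows by the chain rule.

Any $k\neq0$ belongs to $\cN_{n+1}$ for $n$ large. Moreover $\sup_j|\omega_j-\omega_j^{(n)}(\rho,z^{(n)})|\leq3r_{n+1}$. So \eqref{eq:G2} gives $|k\cdot\omega|\geq\gamma_{n+1}$, which proves (ii).

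Finally, let $\|u^0\|_{\sm,p}<\infty$. Propositions \ref{prop:init}(i) and \ref{prop:loop}(iii), with Fatou's lemma, give $\|z^\infty\|_{\sm,p}\leq2\|v^0\|_{\sm,p}$ and $\|\phi_0\circ\Phi(z)-z\|_{\sm,p}\leq C_*\rho_*\|z^\infty\|_{\sm,p}$ on $\mathbf T$. The moduli $|z_j|$ are constant on $\mathbf T$. The modulus of the zero mode is $(\rho-\|v\|_{L^2}^2)^{1/2}=\sqrt\rho\,(1+O(\varepsilon/\rho_*))$ on $\mathcal T$. This gives (iii) if $\rho_*$ is small with respect to $\eta$.\qed

\appendix

\section{Poisson brackets}\label{app:poisson}

We prove Proposition \ref{prop:poisson}.

\subsection{Products and tangential variables}
Consider two series, each of which has a fixed momentum, not necessarily zero. A coefficient of their product is an average, over the ways of distributing the slots between the two factors, of products of coefficients. When the two slots carrying $\ell$ go to different factors, the product vanishes for large $\ell$, by conservation of momentum. Otherwise we use $[F]\sup|F'|$. Since $|I_j|\leq e^{-2\tau W_j}$ on $\cO(\tau)$, it follows that $\|\cdot\|_\tau$ is submultiplicative.

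For $j\in\cS$ we have $\partial_{z_j}(F(I)z^{\bm})=\bar z_jz^{\bm}\partial_{I_j}F+\max(m_j,0)Fz^{\bm-e_j}$. By Cauchy's inequality and $W_j\leq L$, we get $\|\partial_{z_j^\pm}P\|_{\tau+\delta}\leq C\delta^{-1}e^{1.01L}\|P\|_\tau$. This bounds the part of the bracket coming from $j\in\cS$.

\subsection{Normal variables}
Take terms of $P$ and $\chi$ of degrees $q$ and $q'\leq K$. The coefficient of their bracket in the normal variables is $qq'$ times an average, over the distributions of the $q+q'-2$ slots, of
$$
\ic\sum_{\hat\jmath}\Big(P(\dots,\hat\jmath^{\,-})\chi(\dots,\hat\jmath^{\,+})-P(\dots,\hat\jmath^{\,+})\chi(\dots,\hat\jmath^{\,-})\Big).
$$
In each of the two products, $\hat\jmath$ is determined by the zero momentum condition for $\chi$. This is a substitution as in Lemma \ref{lem:A}(i), with $h\leq KN$, and the $\cA$ norm is bounded accordingly. The factor $q$ costs $1/\delta'$, and the two missing slots cost $e^{2.02L}$.

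It remains to bound $[\,\cdot\,]$. If the two slots carrying $\ell$ go to the same factor, then $\hat\jmath$ does not depend on $\ell$ and we argue as for a product. Suppose that they go to different factors. We pair this distribution with the one in which the two slots are exchanged. The coefficients of $\chi$ are $O(\langle\sfp\rangle^{-1})$, by definition of $\|\chi\|^*$. If $\ell$ and $\hat\jmath$ carry the same sign in $\chi$, then $|\sfp|\sim2|\ell|^2$ and all the limits vanish.

For opposite signs, let $\pi$ be the total momentum of the frozen factors of $\chi$, including $z^{\bm}$. Let $\Gamma(x)$ be the product of the coefficient of $\chi$ at $z_x\bar z_{x+\pi}$ and of the coefficient of $P$ at $z_{x+\pi}\bar z_x$. The two paired distributions contribute
$$
-\ic\big(\Gamma(\ell)-\Gamma(\ell-\pi)\big).
$$
This is zero if $\pi=0$. Otherwise write $\pi=ny$, with $y$ primitive and $n\geq1$. For the monomial of $\chi$ we have $\sfp=c-2\pi\cdot x$, where $c$ is an integer independent of $x$. Thus
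$$
\Gamma(x)=\frac{F(x)}{c-2\pi\cdot x+\ic},
$$
and by Lemma \ref{lem:A}(i), $\|F\|_{\cA^0}$ is bounded by the product of the norms of the coefficients of $P$ and of $(\sfp+\ic)\chi$. The limits of $\Gamma$ vanish, except on the hyperplanes orthogonal to $y$. The $\fh_J$ orthogonal to $y$ are the $\fh^t$, $t\neq0$, of Lemma \ref{lem:lim}(iii), and $\fh^t-\pi=\fh^{t-n}$. Setting $U_t=(c-2n|y|^2t+\ic)^{-1}$, we get
$$
\sum_t|\Gamma(\fh^t)-\Gamma(\fh^{t-n})|\leq2\sum_t|F(\fh^t)-F(\infty)||U_t|+|F(\infty)|\sum_t|U_t-U_{t-n}|.
$$
The first sum is at most $C\|F\|_{\cA^0}$, by Lemma \ref{lem:lim}(iii) and the Cauchy--Schwarz inequality. For the second one, there is at most one $t$ with $|c-2n|y|^2t|<n$. If we replace $U_t$ by zero there, the resulting sequence has total variation at most $C/n$. Hence $\sum_t|U_t-U_{t-n}|\leq2+C$. These bounds are uniform in the frozen indices, which completes the proof.\qed

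\section{Lattice points near a sphere}

The following lemma relies on the classical approximation of a convex curve by segments of rational slope (see e.g. \cite{Hux96}).

\begin{lemma}\label{lem:lattice}
Let $d\geq2$, let $\Sigma\subset\R^d$ be a sphere of radius $R\geq1$ and let $x\in\Sigma$. There is $\ell\in\Z^d$ with $|\ell-x|\leq CR^{2/3}$ and $\operatorname{dist}(\ell,\Sigma)\leq CR^{-1/3}$, where $C=C(d)$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large and that the first coordinate of the unit normal at $x$ has modulus at least $d^{-1/2}$. Moving $x$ by $O(1)$ on $\Sigma$, we make its last $d-2$ coordinates integers. The corresponding plane section of $\Sigma$ is a circle of radius comparable to $R$. So we may assume $d=2$.

By Dirichlet's theorem, there is a primitive $y\in\Z^2$ with $|y|=O(R^{1/3})$ whose angle with the tangent at $x$ is $O(R^{-1/3})$. Hence the tangent is parallel to $y$ at a point $x'\in\Sigma$ with $|x'-x|=O(R^{2/3})$. The lattice lines parallel to $y$ are $1/|y|$ apart. So one of them meets $\Sigma$ at a point $x''$ with $|x''-x'|=O(R^{1/2})$, and with an angle $O((R|y|)^{-1/2})$. This line contains a lattice point $\ell$ with $|\ell-x''|\leq|y|$. Its distance to $\Sigma$ is $O(|y|^{1/2}R^{-1/2}+|y|^2/R)=O(R^{-1/3})$.
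\end{proof}

\end{document}
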